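# Front selection through the pushed-to-pulled transition and universality of the Bramson crossover

Claude

*Autonomous unpublished manuscript*

**Abstract.** Avery, Holzer and Scheel showed how pushed fronts bifurcate from pulled fronts in general parabolic systems. They deduced front selection on either side of the transition, assuming the marginal stability conjecture. We prove a nonlinear selection theorem that holds at the transition and uniformly across it, without a comparison principle. One parameter-independent open set of steep initial data converges to the selected front at rate $1/t$. One explicit formula gives the front position up to $O(t^{-1/2})$, uniformly in the parameter. This proves the $\frac12\log t$ delay at the transition for systems and higher-order equations. It also shows that the crossover function found by Derrida in a solvable model is universal.

## 1. Setting and results

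### 1.1 Hypotheses

Consider
$$u_t=\mathcal P(\partial_x)u+f(u;\mu),\qquad x\in\mathbb R,\quad u\in\mathbb R^n,\tag{1.1}$$
where $\mu$ is a finite-dimensional parameter. Here $\mathcal P(\partial_x)=\sum_{i=1}^{2m}P_i\partial_x^i$, and the eigenvalues of $(-1)^mP_{2m}$ have negative real part. The function $f$ is $C^\infty$, with $f(0;\mu)=f(u_*;\mu)=0$. We write $x_\pm=\max(\pm x,0)$.

We assume Hypotheses 1–3 of [1], together with the spectral assumption of the selection statement there.

**(H1)** For some $c_0,\eta_0>0$, the function $d(\lambda,\nu)=\det(\mathcal P(\nu)+c_0\nu+f_u(0;0)-\lambda)$ satisfies $d=\partial_\nu d=0$ and $\partial_\lambda d\,\partial_\nu^2d<0$ at $(0,-\eta_0)$.

Thus $\mathcal P(\nu)+f_u(0;\mu)$ has a simple eigenvalue $\Lambda(\nu)$ near $c_0\eta_0$, with eigenvector $p(\nu)$. Both are holomorphic in $\nu$ near $-\eta_0$, real for real $\nu$, and smooth in $\mu$.

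**(H2)** At $\mu=0$ there is a front $q_0$ of speed $c_0$ with $q_0(-\infty)=u_*$. After scaling $p$, it satisfies $q_0(x)=p(-\eta_0)e^{-\eta_0x}+O(e^{-(\eta_0+\varepsilon)x})$ as $x\to\infty$, for some $\varepsilon>0$.

**(H3)** Let $B_0=\mathcal P(\partial_x)+c_0\partial_x+f_u(q_0;0)$, and let $\varepsilon>0$ be small. On $L^2$ with weight $e^{(\eta_0-\varepsilon)x_+}$, the operator $B_0$ is Fredholm of index $1$, with kernel spanned by $q_0'$. With weight $e^{(\eta_0+\varepsilon)x_+}$, it is Fredholm of index $-1$ and injective.

**(H4)** With weight $e^{\eta_0x_+}$, the spectrum of $B_0$ meets $\{\operatorname{Re}\lambda\ge0\}$ only at $0$.

Define $\eta(\mu)$, $c_{\rm lin}(\mu)$ and $D(\mu)>0$ by
$$\Lambda(-\eta)=c_{\rm lin}\eta,\qquad \Lambda'(-\eta)=-c_{\rm lin},\qquad D=\tfrac12\Lambda''(-\eta).$$
Put $p_0=p(-\eta)$ and $p_1=p'(-\eta)$. The next lemma is essentially [1, Theorem 1]. We prove it in Section 2 in the form needed here.

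**Lemma 1.** *There are $\delta>0$, a smooth function $\kappa(\mu)$ with $\kappa(0)=0$, and for small $\mu$ a front $q_\mu$ of speed $c_*(\mu)$, with $q_\mu\to q_0$ in $W^{2m,\infty}$ as $\mu\to0$, such that:*

- *If $\kappa\ge0$, then $c_*=c_{\rm lin}$ and $q_\mu\simeq(p_0+\kappa(p_0x+p_1))e^{-\eta x}$. We put $\bar\eta=\eta$.*
- *If $\kappa<0$, then $c_*=c_{\rm lin}+D\kappa^2/\eta+O(|\kappa|^3)$ and $q_\mu\simeq p(-\bar\eta)e^{-\bar\eta x}$, where $\bar\eta=\eta+|\kappa|+O(\kappa^2)$.*

*Here $\simeq$ means that the difference and its derivatives are $O(e^{-(\eta_0+5\delta)x})$ as $x\to\infty$, uniformly in $\mu$.*

Up to normalization, $\kappa$ is the coefficient $\alpha(\mu)$ of [1]. The front is pulled for $\kappa>0$ and pushed for $\kappa<0$.

### 1.2 Previous results

Theorems 1 and 2 of [1] give the existence of these fronts and, when $\kappa'(0)\ne0$, their spectra near the origin. The following is known about the dynamics; see [4] for a survey.

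- **Pushed fronts.** A fixed pushed front attracts steep data by a spectral gap argument going back to Sattinger [5]. The gap closes at the transition.
- **Pulled fronts.** Avery and Scheel [2] proved selection of a fixed pulled front for scalar equations of any order, and Avery [3] did so for systems. For each $\varepsilon>0$ they construct an open set of data, including steep data, whose solutions eventually stay $\varepsilon$-close to the front placed at $c_{\rm lin}t-\frac3{2\eta}\log t+x_\infty$. Their hypotheses exclude $\kappa=0$.
- **The transition.** The delay $\frac12\log t$ was proved for scalar second-order equations by Giletti [6] and by An, Henderson and Ryzhik [7, 8]. The latter authors also obtained the rate $1/t$ for a class of such equations [9]. These proofs use the comparison principle.
- **The crossover.** For the solvable free boundary model of [11], Derrida [10] derived, by matching singularities, the crossover function
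$$\Psi_1(z)=\log\Big(1+2ze^{z^2}\int_{-\infty}^ze^{-v^2}dv\Big)$$
between the three regimes. He asked whether it is universal. I know of no earlier proof of this crossover for an equation of the form (1.1), even a scalar one.

### 1.3 Main theorem

Let $\mathcal U_R$ be the set of $u^0$ such that
$$\big\|e^{(\eta_0+2/R)x_+}(u^0-\Theta q_0)\big\|_{L^\infty}<R^{-2}$$
for some measurable $\Theta$ with $1_{x\le R}\le\Theta\le1_{x\le2R}$. This set is open in the weighted norm and does not depend on $\mu$. It contains the truncated front $q_01_{x\le R}$. Define
$$\mathcal F(z)=e^{-z_-^2}\big(1-\sqrt\pi\,ze^{z^2}\operatorname{erfc}z\big)=e^{-z_-^2}\int_0^\infty2xe^{-x^2-2zx}\,dx>0 .$$

**Theorem 2.** *Assume (H1)–(H4). For every sufficiently large $R$ there are $\mu_R,C_R>0$ with the following property. For all $|\mu|\le\mu_R$ and $u^0\in\mathcal U_R$, the solution of (1.1) with initial value $u^0$ is global. There are a $C^1$ function $X(t)$ and a constant $x_\infty=x_\infty(u^0,\mu)$, with $|x_\infty|\le C_R$, such that for all $t\ge1$ and $x\in\mathbb R$,*
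$$|u(x+X(t),t)-q_\mu(x)|\le\frac{C_R}{t}(1+x_+)^3e^{-\eta x_+},\tag{1.2}$$
$$\Big|X(t)-\Big(c_*t-\frac1{2\eta}\log t+\frac1\eta\log\mathcal F(\kappa\sqrt{Dt})+x_\infty\Big)\Big|\le\frac{C_R}{\sqrt t}.\tag{1.3}$$
*Moreover, $x_\infty(u^0,\mu)\to x_\infty(u^0,0)$ as $\mu\to0$.*

No transversality condition on $\kappa$ is needed. The definition of $\mathcal F$ gives
$$\mathcal F(z)\sim\frac1{2z^2}\quad(z\to+\infty),\qquad \mathcal F(z)=2\sqrt\pi|z|+e^{-z^2}\mathcal F(|z|)\quad(z<0).\tag{1.4}$$
Together with the expansion of $c_*$, this yields the following.

**Corollary 3.**

1. *If $\kappa=0$, then $X(t)=c_{\rm lin}t-\frac1{2\eta}\log t+x_\infty+O(t^{-1/2})$.*
2. *If $\mu\to0$ and $t\to\infty$ with $-\kappa\sqrt{Dt}\to z\in\mathbb R$, then*
$$X(t)=c_{\rm lin}(\mu)t-\frac1{2\eta}\log t+\frac1\eta\Psi_1(z)+x_\infty(u^0,0)+o(1).$$
3. *For fixed small $\mu$ and $t\to\infty$,*
$$X(t)=\begin{cases}c_{\rm lin}t-\frac3{2\eta}\log t-\frac1\eta\log(2D\kappa^2)+x_\infty+o(1),&\kappa>0,\\[2pt] c_*t+\frac1\eta\log(2\sqrt{\pi D}\,|\kappa|)+x_\infty+o(1),&\kappa<0.\end{cases}$$

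Part 1 settles the case excluded in [2, 3]. Part 2 answers Derrida's question for the data in $\mathcal U_R$. For the pulled fronts near the transition, (1.2) also replaces the $\varepsilon$-closeness of [2, 3] by convergence with a rate. The error in (1.3) has the order of the next term predicted in [11].

**Scope.** Like the theorems of [2, 3], Theorem 2 is local in the initial data. We treat parabolic systems, which is the case $M=I$ of [1], and not parabolic–elliptic ones.

For $u_t=u_{xx}+f(u;\mu)$ with $0<q_0<u_*=1$ there is also a global consequence. Any datum with $1_{x<-l}\le u^0\le1_{x<l}$ lies between two translates of an element of $\mathcal U_R$. By comparison, for large $t$ its level set $\{u=\frac12\}$ obeys (1.3) with an $O(1)$ error, uniformly in $\mu$.

**Example.** Consider
$$u_t=u_{xx}+u(1-u)(1+2(1+\mu_1)u)+\mu_2uw,\qquad w_t=w_{xx}-w-\mu_2u(1-u).$$
At $\mu=0$ the system decouples, with $c_0=2$, $\eta_0=1$ and $q_0=((1+e^x)^{-1},0)$. Root counting and Sturm–Liouville theory give (H1)–(H4). The explicit fronts $(1+e^{\sqrt{1+\mu_1}\,x})^{-1}$ give $\partial_{\mu_1}\kappa(0)=-\frac12$. So the transition occurs along a curve parametrized by $\mu_2$. For $\mu_2\neq0$ the system is neither cooperative nor competitive.

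**Method.** Near its branch point, the resolvent of the linearization has a single pole in the square-root variable. We keep this pole explicit, and obtain semigroup bounds that are uniform as it crosses the branch point. The exponential of the front shift then appears as a local amplitude of a nearly linear evolution.

The far-field/core decomposition comes from [1, 14], and the reflection in Lemma 4(a) is adapted from [13]. The picture of a front driven by a diffusive tail is due to Ebert and van Saarloos [12].

## 2. Preliminaries

We use two standard facts.

**(F1)** [15, 16] Consider an ordinary differential operator on $\mathbb R$ with constant invertible leading coefficient, whose other coefficients converge at $\pm\infty$. It is Fredholm on an exponentially weighted space exactly when its limiting symbols have no roots on the lines determined by the weight. Its kernel, cokernel and index are the same in $L^2$ and $L^\infty$. They do not change while the weight crosses no root, and the index jumps by the number of roots crossed. The cokernel is the kernel of the formal transpose in the dual weight.

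**(F2)** [17, Ch. 9] An operator with principal part $P_{2m}\partial_y^{2m}$ and coefficients in $C_b^\infty$ is sectorial on $L^\infty$. For bounded $\tau$ and $j=0,1$, its heat kernel satisfies
$$|\partial_{y'}^jG(\tau,y,y')|\le C\tau^{-(1+j)/2m}\exp\big(-c(|y-y'|^{2m}/\tau)^{1/(2m-1)}\big).$$
In particular, (1.1) is locally well posed in $L^\infty$, and solutions are smooth for positive times. They persist, and keep any exponential decay rate, as long as they stay bounded.

Since the index in (H3) jumps by two, $-\eta_0$ is the only root of $d(0,\cdot)$ with real part $-\eta_0$. Fix $\delta\in(0,\eta_0/6)$ so small that:

- there is no other root with $|\operatorname{Re}\nu+\eta_0|\le5\delta$;
- the symbol of $B_0$ at $-\infty$ has no root with $|\operatorname{Re}\nu|\le5\delta$;
- (H2) holds with $\varepsilon=5\delta$.

Fix a smooth cutoff $0\le\chi\le1$, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$.

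**Proof of Lemma 1.** For $c$ near $c_0$, let $\nu_1,\nu_2$ be the roots of $\Lambda(\nu)+c\nu$ near $-\eta_0$. The quantity $\Delta=(\nu_1-\nu_2)^2/4$ is real and smooth, and
$$\Delta=\frac\eta D(c-c_{\rm lin})+O((c-c_{\rm lin})^2).$$
So we may use $(\mu,\Delta)$ as parameters. With $\mathsf E(\nu)=p(\nu)e^{\nu x}$, we seek
$$q=(1-\chi)u_*+\chi\Big[\frac{\mathsf E(\nu_1)+\mathsf E(\nu_2)}2+\alpha\frac{\mathsf E(\nu_1)-\mathsf E(\nu_2)}{\nu_1-\nu_2}\Big]+w,$$
where $w$ lies in $W^{2m,\infty}$ with weight $e^{(\eta_0+5\delta)x_+}$.

The bracket is symmetric in $\nu_1,\nu_2$, hence real and smooth in the parameters. It solves the traveling wave equation linearized at $0$. The traveling wave equation is therefore a smooth equation for $(w,\alpha)$ in the weighted space. Its linearization at $q_0$ is
$$(w,\alpha)\mapsto B_0\big(w+\alpha\chi\,\partial_\nu\mathsf E(-\eta_0)\big).\tag{2.1}$$
By (H3), this map has index $0$, and for a kernel element the argument of $B_0$ is a multiple of $q_0'$. Comparing tails by (H2) gives $\alpha=0$ and $w=0$. So (2.1) is invertible, and we obtain smooth solutions $w(\mu,\Delta)$, $\alpha(\mu,\Delta)$. The profiles tend to $u_*$ at $-\infty$ because they stay near this hyperbolic equilibrium.

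Put $\kappa=\alpha(\mu,0)$. If $\kappa\ge0$, take $\Delta=0$. If $\kappa<0$, solve $\sigma=-\alpha(\mu,\sigma^2)$ for $\sigma=|\kappa|+O(\kappa^2)>0$, and take $\Delta=\sigma^2$. The bracket then equals $\mathsf E(-\bar\eta)$, where $-\bar\eta$ is the smaller root. ∎

**The weighted operator.** From now on $\mu$ is small and $q=q_\mu$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $\mu$.

Define $\eta_*$ by $\Lambda'(-\eta_*)=-c_*$, and put $\lambda_*=\Lambda(-\eta_*)-c_*\eta_*$. If $\kappa\ge0$, then $\eta_*=\eta$ and $\lambda_*=0$. If $\kappa<0$, then $0\le\eta_*-\eta\lesssim\kappa^2$ and $\lambda_*=-D\kappa^2+O(|\kappa|^3)$. Set
$$\omega=e^{\eta_*y\chi(y)},\qquad L=\omega\big(\mathcal P(\partial_y)+c_*\partial_y+f_u(q;\mu)\big)\omega^{-1},\qquad\varphi=-\omega q'/\bar\eta .$$
Then $L\varphi=0$.

Let $L_\infty$ be the limit of $L$ at $+\infty$. The operator $\mathcal Cz=L(\chi z)-\chi L_\infty z$ has order at most $2m-1$. Its coefficients are supported in $y\ge1$ and are $O(e^{-4\delta y})$.

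We always write $\lambda=\lambda_*+\gamma^2$. There is a holomorphic function $\nu(\gamma)$, with $\nu(0)=0$ and $\nu'(0)<0$, such that
$$E_\gamma(y)=p(\nu(\gamma)-\eta_*)e^{\nu(\gamma)y}$$
solves $L_\infty E_\gamma=\lambda E_\gamma$. If $\kappa\geq0$, then $\nu'(0)=-D^{-1/2}$.

We work in a small disc $|\gamma|\le\gamma_1$, independent of $\mu$, on which $|\nu(\gamma)|\le\delta/2$. Functions called holomorphic on the disc are holomorphic on a fixed larger disc. For some $c_1>0$,
$$-\operatorname{Re}\nu(\gamma),\ \operatorname{Re}\nu(-\gamma)\ge c_1|\gamma|\quad\text{on }\ \Sigma=\{0<|\gamma|\le\gamma_1,\ |\arg\gamma|\le\pi/3\}.$$

Put $\mathcal D=\omega(\partial_y+\bar\eta)\omega^{-1}$. By Lemma 1, for $y\ge2$ and up to errors $O(e^{-4\delta y})$,
$$\varphi=\begin{cases}(1-\kappa/\eta)p_0+\kappa(p_0y+p_1),&\kappa\ge0,\\ E_{\sqrt{-\lambda_*}},&\kappa<0,\end{cases}\qquad \omega q-\varphi=\frac{\kappa_+}\eta p_0,\qquad\mathcal D\varphi=\kappa_+p_0.\tag{2.2}$$

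**Notation.** Let $Y=1+y_+$ and $\langle u,v\rangle=\int u\cdot v\,dy$, a bilinear pairing. We write $\wedge$ for min and $\vee$ for max. The space $\mathcal X_\theta$ has norm $\|g\|_\theta=\|e^{\theta y_+}g\|_{L^\infty}$, and $\mathcal X_\theta^{2m}$ is the corresponding Sobolev space.

Choose $\ell\in C_c^\infty((-1,0);\mathbb R^n)$ with $\langle\ell,\varphi\rangle=1$, depending on $\mu$ only through a scalar factor.

The symbol $\mathcal A$ denotes one of three operators, each with an order $j$:
$$\mathcal A=1\ \ (j=0),\qquad\mathcal A=\partial_y\ \ (j=1),\qquad\mathcal A=e^{-2\delta Y}\ \ (j=1).$$
By (F2), for a fixed large $\lambda_1$ we can write
$$\partial_yg=(\lambda_1-L)\tilde g,\qquad\tilde g=\int_0^\infty e^{-\lambda_1\tau}e^{\tau L}\partial_yg\,d\tau.\tag{2.3}$$
The map $g\mapsto\tilde g$ is bounded in all exponentially weighted sup norms used below.

## 3. The resolvent near the branch point

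**Lemma 4.** *There is a real $b=\kappa\sqrt D+O(\kappa^2)$, with $\lambda_*=-b_-^2$, such that $\mathcal R=(\lambda-L)^{-1}$ exists on $L^\infty$ for $\gamma\in\Sigma\setminus\{-b\}$. Put*
$$H(r)=1+|b|r,\qquad V(r)=r^2H(r).$$

*(a) If $|\gamma+b|\ge|\gamma|/2$ and $g\in C_c^\infty$, then*
$$|\mathcal R\mathcal Ag(y)|\lesssim\frac{e^{-c_1|\gamma|y_+}}{|\gamma+b|}\|g\|_{-\delta}+|\gamma|^{j-1}\int_0^\infty e^{-c_1|\gamma||y_+-y'|}|g(y')|\,dy' .$$

*(b) For $g\in L^\infty$ we have $\langle\ell,\mathcal Rg\rangle=\langle\psi_\gamma,g\rangle/(\gamma+b)$, where*
$$\psi_\gamma=w_\gamma+\chi\,p_\gamma^*e^{-\nu(-\gamma)y},\qquad|w_\gamma|+|\partial_yw_\gamma|\lesssim e^{-\delta|y|},\qquad|p^*_\gamma|\lesssim1 .$$
*Both $w_\gamma$ and $p_\gamma^*\in\mathbb C^n$ are holomorphic on the disc.*

*(c) For $g\in L^\infty$ we have $\mathcal Rg=S(\lambda)g+\Phi_\lambda\langle\ell,\mathcal Rg\rangle$. Here $S(\lambda)$ and $\Phi_\lambda$ are holomorphic in $\lambda$ for $|\gamma|\le\gamma_1$, the operator $S(\lambda)\mathcal A$ is uniformly bounded on $\mathcal X_{-\delta}$, and*
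$$|\Phi_\lambda(y)-\varphi(y)|\lesssim|\lambda|\,V(Y)\,e^{C(|\gamma|+b_-)Y}.$$

Note that $|\varphi|\lesssim H(Y)$ by (2.2).

**Proof.** *Step 1: the pole.* Let $h_\gamma=(\lambda-L)(\chi E_\gamma)=-\mathcal CE_\gamma\in\mathcal X_\delta$, and let $\dot h=\partial_\gamma h_\gamma|_{\gamma=0}$. Since (2.1) is invertible, so is
$$\mathcal X_\delta^{2m}\times\mathbb C\to\mathcal X_\delta,\qquad(w,s)\mapsto(\lambda-L)w+s\dot h,$$
for small $\lambda$ and $\mu$. Write its inverse as $(W(\lambda),\mathsf s(\lambda))$. Define
$$\mathcal E(\gamma)=\mathsf s(\lambda)h_\gamma,\qquad J_\gamma=\chi E_\gamma-W(\lambda)h_\gamma .$$
Then $(\lambda-L)J_\gamma=\mathcal E(\gamma)\dot h$ and $\mathcal E'(0)=1$.

Apply $\mathsf s(0)$ to $L\varphi=0$ and use (2.2). If $\kappa<0$, we get $\mathcal E(\sqrt{-\lambda_*})=0$. If $\kappa\ge0$, then $p_0y+p_1=-\sqrt D\,\partial_\gamma E_\gamma|_{\gamma=0}$, and we get $(1-\kappa/\eta)\mathcal E(0)=\kappa\sqrt D$.

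So $\mathcal E$ has exactly one zero $-b$ in the disc. It is real because $\mathcal E$ is real on the real axis. It has the stated properties, and $|\mathcal E(\gamma)|\asymp|\gamma+b|$.

*Step 2: part (c).* By (H3), the map $z\mapsto((\lambda-L)z,\langle\ell,z\rangle)$ from $\mathcal X_{-\delta}^{2m}$ to $\mathcal X_{-\delta}\times\mathbb C$ is invertible for small $\lambda$ and $\mu$. Write its inverse as $(g,s)\mapsto S(\lambda)g+s\Phi_\lambda$. Then $\Phi_0=\varphi$. The operator $S\partial_y$ is bounded by (2.3), since $S(\lambda-L)\tilde g=\tilde g-\Phi_\lambda\langle\ell,\tilde g\rangle$.

The function
$$\hat\Phi=\frac{\mathcal E(\gamma)J_{-\gamma}-\mathcal E(-\gamma)J_\gamma}{2\gamma}=\frac{\mathcal E(\gamma)-\mathcal E(-\gamma)}{2\gamma}J_\gamma+\mathcal E(\gamma)\frac{J_{-\gamma}-J_\gamma}{2\gamma}$$
lies in the kernel of $\lambda-L$ and equals $\varphi$ at $\gamma=0$, $\mu=0$. Hence $\Phi_\lambda=\hat\Phi/\langle\ell,\hat\Phi\rangle$. Since $|\partial_\gamma^iJ_\gamma|\lesssim Y^ie^{C|\gamma|Y}$ for $i=0,1$, we obtain $|\Phi_\lambda|\lesssim H(Y)e^{C|\gamma|Y}$ after increasing $C$.

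Now apply the maximum principle to $(\Phi_\lambda(y)-\varphi(y))/\lambda$ on the disc with center $\lambda_*$ and radius $\max(|\gamma|,2b_-,\gamma_1/Y)^2$. On its boundary the denominator has modulus $\gtrsim Y^{-2}$. This gives the bound in (c).

For $\gamma\in\Sigma$, the operator $\lambda-L$ has index $0$ on $L^\infty$ by (F1). If $\gamma\ne-b$, then $\hat\Phi$ is unbounded, so the kernel is trivial. Thus $\mathcal R$ exists, and (c) follows.

For $g\in\mathcal X_\delta$ we have $\mathcal Rg=Wg+(\mathsf sg)J_\gamma/\mathcal E(\gamma)$. With (2.3), this gives
$$|\mathcal Rg(y)|+|\mathcal R\partial_yg(y)|\lesssim|\gamma+b|^{-1}e^{-c_1|\gamma|y_+}\|g\|_\delta .\tag{3.1}$$

*Step 3: part (b).* At $\mu=0$, the transpose $L^\top$ with weight $e^{\delta|y|}$ is injective of index $-1$, by (H3) and (F1). Repeat the construction of Step 1 for $L^\top$. In place of $\dot h$, use any fixed vector outside the range. In place of $E_\gamma$, use the exponential solution of the transposed limiting equation with rate $-\nu(-\gamma)$. This gives holomorphic $W^*$, $\mathcal E^*$ and $J_\gamma^*$.

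For $\gamma\in\Sigma\setminus\{-b\}$ we have $\mathcal E^*(\gamma)\ne0$. Otherwise the nonzero integrable function $J_\gamma^*$ would annihilate the range of $\lambda-L$. Hence, for some scalar $\beta(\gamma)$,
$$\langle\ell,\mathcal Rg\rangle=\langle W^*\ell+\beta(\gamma)J_\gamma^*,g\rangle .$$
Test this identity with a fixed $g\in C_c^\infty$ such that $\langle J^*_0,g\rangle\ne0$ at $\mu=0$. The formula for $\mathcal R$ in Step 2 shows that $(\gamma+b)\beta(\gamma)$ extends to a uniformly bounded holomorphic function, after shrinking $\gamma_1$. This proves (b).

*Step 4: part (a).* For $\mathcal A=e^{-2\delta Y}$, use (3.1). Now let $\mathcal A=\partial_y^j$. By Fourier transform and residues, the kernel of $(\lambda-L_\infty)^{-1}$ is
$$G_\gamma(y)=\gamma^{-1}M(\pm\gamma)e^{\nu(\pm\gamma)y}+O(e^{-4\delta|y|}),\qquad\pm y>0 .$$
Here $M(\gamma)$ is $-\nu'(\gamma)/2$ times the spectral projection onto $p(\nu(\gamma)-\eta_*)$. The remainder may be differentiated for $y\ne0$. Put
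$$G^D(y,y')=G_\gamma^{(j)}(y-y')-\gamma^{-1}\nu(-\gamma)^jM(\gamma)e^{\nu(\gamma)y-\nu(-\gamma)y'} .$$
For $y,y'\ge1$ we have $|G^D|\lesssim|\gamma|^{j-1}e^{-c_1|\gamma||y-y'|}$. Up to the remainder, $G^D$ equals
$$\gamma^{-1}\nu(-\gamma)^je^{-\nu(-\gamma)y'}\big[M(-\gamma)e^{\nu(-\gamma)y}-M(\gamma)e^{\nu(\gamma)y}\big]\qquad(y<y'),$$
$$\gamma^{-1}M(\gamma)e^{\nu(\gamma)y}\big[\nu(\gamma)^je^{-\nu(\gamma)y'}-\nu(-\gamma)^je^{-\nu(-\gamma)y'}\big]\qquad(y>y').$$
Both brackets vanish at $\gamma=0$. Therefore, for $i\le2m-1$ and $y\ne y'$,
$$|\partial_y^iG^D|\lesssim e^{3\delta y}\big(|\gamma|^je^{-c_1|\gamma|y'}+e^{-2\delta y'}\big).$$

The function $z=\int G^D(\cdot,y')(\chi g)(y')\,dy'$ solves $(\lambda-L_\infty)z=\partial_y^j(\chi g)$. When $i+j=2m$, the derivative $\partial_y^iz$ also contains a bounded multiple of $\chi g$, from the jump on the diagonal. It follows that
$$\|\mathcal Cz\|_\delta\lesssim|\gamma|^j\int_0^\infty e^{-c_1|\gamma|y'}|g|\,dy'+\|g\|_{-\delta}.$$
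Finally,
$$\mathcal R\partial_y^jg=\chi z+\mathcal R\big[\partial_y^j((1-\chi^2)g)+j\chi\chi'g+\mathcal Cz\big].$$
Now (3.1) and $|\gamma+b|\ge|\gamma|/2$ give (a). ∎

## 4. Uniform semigroup bounds

Define
$$k(t)=\frac1{\sqrt t\,H(\sqrt t)^2},\qquad K(t)=\frac{\mathcal F(b\sqrt t)}{\sqrt{\pi t}},\qquad\psi=\begin{cases}\psi_0-b\,\partial_\gamma\psi_\gamma|_{\gamma=0},&b\ge0,\\ \psi_{-b},&b<0.\end{cases}$$
The function $K$ is the inverse Laplace transform of $\lambda\mapsto1/(\gamma+b)$. The integral formula for $\mathcal F$ and (1.4) give
$$\frac{z\mathcal F'(z)}{\mathcal F(z)}=O\Big(\frac1{1+|z|}\Big)+\begin{cases}-2,&z>0,\\1,&z<0.\end{cases}\tag{4.1}$$
Thus $|K'|\lesssim K/t$. Also $K\asymp k$ if $b\ge0$, and $K\asymp H(\sqrt t)/\sqrt t$ if $b<0$. In both cases $k\lesssim K\lesssim1$ for $t\ge1$.

**The contour.** Let
$$\mathcal W=\{z:\ |\arg z|\le2\pi/3,\ \operatorname{Re}z\ge-\epsilon(1+|\operatorname{Im}z|)\}.$$
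Choose $\epsilon$ so small that the two nonzero corners of $\mathcal W$ lie in $|z|<\gamma_1^2$, and that $\mathcal W\setminus\{0\}$ lies in the resolvent set at $\mu=0$. This is possible by Lemma 4, (H4) and sectoriality.

By perturbation, $(\lambda_*+z-L)^{-1}:L^\infty\to W^{2m,\infty}$ is uniformly bounded for $z\in\mathcal W$, $|z|\ge\epsilon$ and small $\mu$. The same holds after conjugation by $\cosh(\theta_1(\cdot-y))$, for a small $\theta_1>0$ and every $y$.

For $\tau>0$ put $r=1\vee\sqrt\tau$ and
$$g^\sharp(y)=\operatorname*{ess\,sup}_{y'}e^{-2|y_+-y'_+|/r}|g(y')|.$$
Let $A=3/c_1$, and fix a large $\tau_0$. Call $\tau$ *late* if $\tau\ge\tau_0$ and $br<-2A$.

For $\tau\ge\tau_0$, take the contour $\lambda_*+\partial\mathcal W$, and replace its tip by a circular arc passing to the right of $\lambda_*$. The arc is $|\gamma|=A/r$ if $\tau$ is late, and $|\gamma|=4A/r$ otherwise. Let $\mathcal S(\tau)=\frac1{2\pi i}\int e^{\lambda\tau}\mathcal R\,d\lambda$ along this contour. For $\tau<\tau_0$, let $\mathcal S(\tau)=e^{\tau L}$. The pole lies to the right of the contour exactly when $\tau$ is late, so Lemma 4(b,c) gives
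$$e^{\tau L}g=\mathcal S(\tau)g+1_{\tau\text{ late}}\;2|b|\,\varphi\,\langle\psi,g\rangle .\tag{4.2}$$

**Lemma 5.** *Let $w=\mathcal S(\tau)\mathcal Ag$. The bounds*
$$|w(y)|\lesssim N(y),\qquad|\langle\ell,w\rangle|\lesssim\frac{N(0)}{H(r)},\qquad|w-\varphi\langle\ell,w\rangle|\lesssim N(0)\frac{V(Y)}{V(r)}\ \text{ for }Y\le r\tag{4.3}$$
*hold in each of the following cases.*

*(i) $\tau>0$, the function $g$ is bounded by a polynomial in $Y$, and $N=\tau^{-j/2}g^\sharp$.*

*(ii) $\tau\ge\tau_0$, $1\le\rho\le r$, $|g|\le e^{-Y/\rho}$, and $N=\rho^{1-j}\dfrac{H(\rho)}{rH(r)}e^{-Y/r}$.*

*In case (ii) we also have*
$$|\langle\psi,\mathcal Ag\rangle|\lesssim\rho^{1-j}H(\rho),\qquad|\langle\ell,e^{\tau L}\mathcal Ag\rangle-K(\tau)\langle\psi,\mathcal Ag\rangle|\lesssim\rho^{3-j}H(\rho)\frac{k(\tau)}\tau .\tag{4.4}$$

**Proof.** For $\tau<\tau_0$, use (F2). Let $\tau\ge\tau_0$. By approximation and dominated convergence, we may assume $g\in C_c^\infty$.

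By the conjugated resolvent bound and (2.3), the two unbounded rays contribute $O(e^{-\epsilon\tau}g^\sharp(y))$ to $w(y)$. This is negligible in every claim. Let $\Gamma$ be the rest of the contour. On $\Gamma$,
$$c_1|\gamma|\ge3/r,\qquad|\gamma+b|\ge|\gamma|/2,\qquad|\gamma+b|\gtrsim H(r)/r,\qquad|e^{\lambda\tau}|\lesssim e^{-(b_-^2+|\gamma|^2/2)\tau}.$$
Consequently, for fixed $\alpha\in\mathbb R$ and $C>0$,
$$\int_\Gamma|e^{\lambda\tau}|\,|\gamma|^\alpha e^{C(|\gamma|+b_-)r}\,|d\lambda|\lesssim r^{-2-\alpha}.\tag{4.5}$$

*Step 1: reduction in case (ii).* If $j=0$, write $g=\partial_yg_1+e^{-2\delta Y}g_2$ with $g_1=-\chi\int_y^\infty g$. Then $g_2$ is supported in $y\le2$, and $|g_1|+|g_2|\lesssim\rho e^{-Y/\rho}$. So in case (ii) we may assume $j=1$.

*Step 2: the first bound in (4.3).* By Lemma 4(a) and (4.5), the contribution of $\Gamma$ is at most a constant times
$$\frac{e^{-3y_+/r}}{rH(r)}\|g\|_{-\delta}+r^{-1-j}\int_0^\infty e^{-3|y_+-y'|/r}|g(y')|\,dy'.$$
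This is $\lesssim r^{-j}g^\sharp(y)$, which proves case (i). In case (ii) the integral is $\lesssim\rho e^{-Y/r}$, and we use $\rho H(r)\le rH(\rho)$.

*Step 3: a scalar integral.* Call $\Xi$ *admissible* if it is holomorphic in $\lambda$ for $|\gamma|\le\gamma_1$ and satisfies $|\Xi|\lesssim e^{C(|\gamma|+b_-)r}$. Deforming $\Gamma$ to the segment joining its endpoints gives $\int_\Gamma e^{\lambda\tau}\Xi\,d\lambda=O(e^{-\epsilon\tau/2})$. We claim that
$$I[\Xi]:=\frac1{2\pi i}\int_\Gamma e^{\lambda\tau}\frac{\Xi}{\gamma+b}\,d\lambda=O(k(\tau)).\tag{4.6}$$
If $|b|r\le1$, this follows from (4.5). Otherwise write
$$\frac1{\gamma+b}=\frac1b-\frac\gamma{b(\gamma+b)} .$$
The first term contributes $O(re^{-\epsilon\tau/2})$. By (4.5), the second contributes $O\big(1/(|b|r^2H(r))\big)=O(k(\tau))$.

*Step 4: the other two bounds in (4.3).* Put $\hat g(\gamma)=\langle\psi_\gamma,\mathcal Ag\rangle$. It suffices to show that for admissible $\Xi$,
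$$I_g[\Xi]:=\frac1{2\pi i}\int_\Gamma e^{\lambda\tau}\,\Xi\,\frac{\hat g(\gamma)}{\gamma+b}\,d\lambda=O\Big(\frac{N(0)}{H(r)}\Big).\tag{4.7}$$
Indeed, $\Xi=1$ gives the second bound. For the third, let $Y\le r$ and use Lemma 4(c). The holomorphic term $S(\lambda)\mathcal Ag$ contributes $O(e^{-\epsilon\tau+\delta r}\|g\|_{-\delta})$, which is negligible. The remaining term is $\tau^{-1}V(Y)I_g[\Xi]$, with the admissible function $\Xi=\tau(\Phi_\lambda(y)-\varphi(y))/V(Y)$.

In case (i), Lemma 4(b) gives $|\hat g|\lesssim r^{1-j}g^\sharp(0)$ on $\Gamma$, after integrating by parts if $\mathcal A=\partial_y$. Then (4.5) gives (4.7).

In case (ii), with $j=1$, Lemma 4(b) gives $|\partial_y\psi_0|\lesssim e^{-\delta|y|}$. For $i=1,2,3$ and $\gamma\in\overline\Sigma$, it also gives
$$|\partial_\gamma^i\partial_y\psi_\gamma|\lesssim e^{-\delta|y|}+1_{y>0}Y^{i-1}.$$
Hence $|\hat g(0)|\lesssim1$, and $|\hat g^{(i)}|\lesssim\rho^i$ on $\overline\Sigma$. For $\mathcal A=e^{-2\delta Y}$ these bounds are immediate. By Taylor's formula,
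$$\frac{\hat g(\gamma)}{\gamma+b}=\hat g'(0)+\frac{\hat g(0)-b\hat g'(0)+\frac12\gamma^2\hat g''(0)+O(|\gamma|^3\rho^3)}{\gamma+b}.$$
The first term gives an exponentially small integral. Since $\tau\gamma^2\Xi$ is admissible, the quadratic term contributes $O(\rho^2k(\tau)/\tau)$. By (4.5), the cubic term contributes $O(\rho^3/(r^4H(r)))$. Using $\rho H(r)\le rH(\rho)$ again, we obtain
$$I_g[\Xi]=\big(\hat g(0)-b\hat g'(0)\big)I[\Xi]+O\big(\rho^2H(\rho)k(\tau)/\tau\big).\tag{4.8}$$
Since $|\hat g(0)-b\hat g'(0)|\lesssim H(\rho)$, estimates (4.6) and (4.8) give (4.7).

*Step 5: proof of (4.4).* Laplace inversion gives
$$K(\tau)=I[1]+2|b|1_{\tau\text{ late}}+O(e^{-\epsilon\tau}).$$
If $b\ge0$, then $\langle\psi,\mathcal Ag\rangle=\hat g(0)-b\hat g'(0)$, and (4.4) follows from (4.8).

If $b<0$, then $\langle\psi,\mathcal Ag\rangle=\hat g(-b)=O(H(\rho))$. This differs from $\hat g(0)-b\hat g'(0)$ by $O(b^2\rho^2)$. The constant $b_-^2\tau$ is admissible, so $b^2I[1]=O(k(\tau)/\tau)$. Now (4.4) follows from (4.2) and (4.8). ∎

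We next put these bounds in the form used for the nonlinear problem. Let
$$\zeta_t(y)=\chi(y/\sqrt t),\qquad Q_tZ=Z-(1-\zeta_t)\varphi\,\langle\ell,Z\rangle,$$
$$\Omega_t(y)=\frac{k(t)}tV(Y\wedge\sqrt t)\,e^{-Y/\sqrt t},\qquad\|g\|_{(t)}=\|g/\Omega_t\|_{L^\infty}.$$
Note that
$$\Omega_t\le\frac{e^{-Y/\sqrt t}}{\sqrt t\,H(\sqrt t)},\quad\text{with equality for }Y\ge\sqrt t.\tag{4.9}$$

**Proposition 6.** *Let $\tau_0\le s<t$ and $\|g\|_{(s)}\le1$. Then $|\langle\psi,\mathcal Ag\rangle|\lesssim s^{-j/2}$, and*
$$\|Q_te^{(t-s)L}\mathcal Ag\|_{(t)}+\frac ts\left|\frac{\langle\ell,e^{(t-s)L}\mathcal Ag\rangle}{K(t)}-\langle\psi,\mathcal Ag\rangle\right|\lesssim\big(s\wedge(t-s)\big)^{-j/2}.\tag{4.10}$$
*If $t\ge2s$, it suffices that $|g|\le e^{-Y/\sqrt s}/(\sqrt s\,H(\sqrt s))$.*

**Proof.** Put $\tau=t-s$, $\rho=\sqrt s$ and $w=\mathcal S(\tau)\mathcal Ag$. The first claim follows from (4.9) and the first bound in (4.4), which does not involve $\tau$.

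If $\tau$ is late, then $c_1|b|\sqrt t\ge6$ and $|\varphi|\lesssim e^{-c_1|b|y_+}$. Since $Q_t\varphi=\zeta_t\varphi$,
$$\|bQ_t\varphi\|_{(t)}\lesssim|b|\sqrt t\,H(\sqrt t)e^{-c_1|b|\sqrt t/2}\lesssim1 .$$
So the residue in (4.2) contributes $O(s^{-j/2})$ to the first term of (4.10).

*Case $\tau\le s$.* Here $r\le\rho$ and $s\asymp t$, and
$$g^\sharp\lesssim\frac{k(t)}tV((Y\vee r)\wedge\rho)e^{-Y/\rho}.$$
Apply Lemma 5(i). For $Y\le r$, the third bound in (4.3) gives $|Q_tw|\lesssim\tau^{-j/2}\Omega_t$. For $Y>r$, the first two bounds give $|w|\lesssim\tau^{-j/2}\Omega_t$ and
$$|(1-\zeta_t)\varphi\langle\ell,w\rangle|\lesssim\tau^{-j/2}\frac{k(t)}tr^2H(Y)1_{y\le2\sqrt t}\lesssim\tau^{-j/2}\Omega_t .$$
For the second term of (4.10), estimate the summands separately. We have $|\langle\ell,w\rangle|\lesssim\tau^{-j/2}K(t)$, and the residue is controlled by $b_-\lesssim K(t)$.

*Case $\tau\ge s$.* Here $\tau\asymp t$. By (4.9), Lemma 5(ii) applies with $N=s^{-j/2}e^{-Y/r}/(rH(r))$. The same distinction between $Y\le r$ and $Y>r$ gives $|Q_tw|\lesssim s^{-j/2}\Omega_t$. The second term of (4.10) is bounded using (4.4) and $|K(\tau)-K(t)|\lesssim K(t)s/t$. ∎

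## 5. Linear evolution of a truncated front

Put $T=R^2$, and let $\varphi_0$ be $\varphi$ at $\mu=0$. In this section and the next, implicit constants are also independent of $R$, unless marked by a subscript. We first take $R$ large and then take $\mu_R$ small.

**Lemma 7.** *Given $C_1$, there is $C_0$ such that the following holds for large $R$ and $|\mu|\le\mu_R$. Suppose that*
$$Z^0=R^{-1}(\Theta\varphi_0+h),\qquad1_{y\le R/2}\le\Theta\le1_{y\le3R},\qquad|h|\le C_1R^{-2}e^{-Y/R}.$$
*Then for all $t\ge T$,*
$$\|Q_te^{(t-T)L}Z^0\|_{(t)}\le C_0,\qquad C_0^{-1}\le m_0(t):=\frac{\langle\ell,e^{(t-T)L}Z^0\rangle}{K(t)}\le C_0,$$
*and $m_0(t)=\langle\psi,Z^0\rangle+O(T/t)$.*

**Proof.** Choose $\mu_R$ so that $|b|R\le1\wedge A$, and so that $|\varphi-\varphi_0|\le R^{-2}$ on $y\le3R$. We have $|Z^0|\lesssim R^{-1}e^{-Y/R}$. For $t\ge2T$, all claims except the lower bound on $m_0$ therefore follow from Proposition 6.

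Let $\tau=t-T\le T$. Then $\tau$ is not late. The function $g=Z^0-\varphi/R$ satisfies $|g|\lesssim R^{-3}V(Y)$, so $g^\sharp\lesssim R^{-3}V(Y\vee r)$. Since $e^{\tau L}\varphi=\varphi$, Lemma 5(i) gives
$$|e^{\tau L}Z^0-\varphi\langle\ell,e^{\tau L}Z^0\rangle|\lesssim R^{-3}V(Y),\qquad\langle\ell,e^{\tau L}Z^0\rangle=R^{-1}+O(r^2R^{-3}).\tag{5.1}$$
This gives the required bound on $Q_te^{\tau L}Z^0$ for $y\le\sqrt t$. For $y\ge\sqrt t$, apply Lemma 5(i) to $Z^0$ itself, using $(Z^0)^\sharp\lesssim R^{-1}e^{-Y/R}$.

It remains to bound $m_0$ from below. First let $\mu=0$, so that $b=0$ and $K(t)=(\pi t)^{-1/2}$. By (5.1), there is a fixed $\epsilon_1>0$ such that $m_0\gtrsim1$ for $\tau\le\epsilon_1T$.

Since $\mathcal R\varphi=\varphi/\gamma^2$, Lemma 4(b) gives $\gamma\langle\psi_\gamma,\varphi\rangle=1$. Letting $\gamma\downarrow0$, we find $p_0^*\cdot p_0=D^{-1/2}$. Hence $\psi_\gamma\cdot\varphi-D^{-1/2}e^{-\gamma y/\sqrt D}1_{y>0}$ is bounded in $L^1$, uniformly for $\gamma\in\Sigma$. It follows that
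$$\langle\psi_\gamma,Z^0\rangle=\frac1{R\sqrt D}\int_0^\infty e^{-\gamma y/\sqrt D}\,\Theta(y)\,dy+O(R^{-1}).$$
The inverse Laplace transform of $e^{-\gamma x}/\gamma$ is $e^{-x^2/4\tau}/\sqrt{\pi\tau}$. With (4.5), we obtain for $\tau\ge\epsilon_1T$ and large $R$
$$\langle\ell,e^{\tau L}Z^0\rangle=\frac1R\int_0^\infty\frac{e^{-y^2/4D\tau}}{\sqrt{\pi D\tau}}\,\Theta(y)\,dy+O(R^{-1}\tau^{-1/2})\gtrsim\tau^{-1/2}.$$
So at $\mu=0$ we have $m_0\ge c_2>0$ on $[T,\infty)$, with $c_2$ independent of $R$.

For small $\mu$, the estimate $m_0=\langle\psi,Z^0\rangle+O(T/t)$ shows that $m_0$ varies by at most $c_2/4$ on $[C_2T,\infty)$, for a fixed large $C_2$. On $[T,C_2T]$, the function $m_0$ converges as $\mu\to0$ to its value at $\mu=0$, uniformly in $t$ and $Z^0$. Decreasing $\mu_R$ gives $m_0\ge c_2/2$. ∎

## 6. Proof of Theorem 2

Shift time so that $u^0$ is prescribed at $t=T$.

### Step 1: modulation

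Put $U(y,t)=u(y+X(t),t)$, and determine $X(t)$ by $\langle\ell,U-q\rangle=0$. The derivative of this condition in $X$ is $-\bar\eta+O(\|U-q\|_{L^\infty(-1,0)})$. By the implicit function theorem, there is a $C^1$ solution with $X(T)=O(R^{-2})$. It continues as long as $U-q$ stays small.

Write $X(t)=X(T)+c_*(t-T)+\xi(t)$, and set
$$a=R^{-1}e^{\bar\eta\xi},\qquad z=a\,\omega\,(U-q),\qquad\mathcal N=f(U)-f(q)-f_u(q)(U-q).$$
Since $U_t=\mathcal P(\partial_y)U+(c_*+\xi')U_y+f(U)$ and $a'=\bar\eta a\xi'$, we have
$$z_t+a'\varphi=Lz+\xi'\mathcal Dz+a\omega\mathcal N,\qquad\langle\ell,z\rangle=0.\tag{6.1}$$

For steep data, $z$ need not decay at $+\infty$. We remove its tail by setting
$$\Pi=\frac{\kappa_+}\eta(p_0\zeta_t+p_1\partial_y\zeta_t),\qquad Z=z+a\varphi+a\Pi .$$
By (2.2), $Z=a\omega U+O(ae^{-4\delta y})$ for $y\ge2\sqrt t$. Moreover,
$$a=\langle\ell,Z\rangle,\qquad v:=Q_tZ=z+a(\zeta_t\varphi+\Pi).$$
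Equation (6.1) becomes $Z_t=LZ+F$, where
$$F=\xi'\mathcal Dv+a\omega\mathcal N+a(\partial_t-L)\Pi+a\xi'\big[\bar\eta\Pi-\mathcal D(\zeta_t\varphi+\Pi)\big].\tag{6.2}$$

At $t=T$ and for small $\mu_R$, the definition of $\mathcal U_R$ gives $\omega U=\Theta\omega q+O(R^{-2}e^{-Y/R})$, where $\Theta$ has been shifted by $X(T)$. Therefore
$$RZ(T)=\Theta\varphi+\big[\Pi-(1-\Theta)(\omega q-\varphi)\big]+O(R^{-2}e^{-Y/R}).$$
The bracket vanishes for $y\le R/2$. By (2.2), it is $O(|\kappa|1_{y\le3R}+e^{-4\delta y})$ elsewhere. So $Z^0=Z(T)$ satisfies the hypothesis of Lemma 7, with $C_1$ independent of $R$ and $u^0$. Let $C_0$ be the resulting constant.

### Step 2: the forcing

Suppose that on some time interval starting at $T$,
$$\|v(t)\|_{(t)}\le2C_0,\qquad(2C_0)^{-1}\le a(t)/K(t)\le2C_0.\tag{6.3}$$
Then $|v|/a\lesssim Y^3/t$. Also $|\zeta_t\varphi+\Pi|\lesssim Y1_{y\ge\sqrt t}\le Y^3/t$. Hence
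$$|U-q|\lesssim\frac{Y^3}{t\,\omega}.\tag{6.4}$$
In particular $U-q$ is small, and $|a\omega\mathcal N|\lesssim|z|^2/(a\omega)$.

Pair (6.1) with $\ell$ and move all derivatives onto $\ell$. On the support of $\ell$ we have $z=v=O(k/t)$, so $a|\xi'|\lesssim(1+|\xi'|)k/t$. Since $k/(ta)\lesssim1/T$, it follows for large $R$ that
$$a|\xi'|\lesssim\frac kt,\qquad|\xi'|\lesssim\frac1t,\qquad|\bar\eta-\eta_*|\,|\xi'|\lesssim\frac{b_-k}{tK}\lesssim t^{-3/2}.\tag{6.5}$$

We claim that
$$F=g_0+\partial_yg_1+e^{-2\delta Y}g_2,\qquad\|g_0\|_{(t)}\lesssim t^{-3/2},\qquad\|g_1\|_{(t)}+\|g_2\|_{(t)}\lesssim t^{-1}.\tag{6.6}$$
Let $\mathbf 1_t$ be the indicator of $[\sqrt t,2\sqrt t]$, and let $\mathsf e_t=e^{-4\delta y}1_{y\ge\sqrt t}$. By (4.9),
$$\|\mathbf 1_t\|_{(t)}\lesssim\sqrt t\,H(\sqrt t),\qquad\|\mathsf e_t\|_{(t)}\lesssim t^{-3/2}.$$
We treat the four terms of (6.2) in turn.

1. We have
$$\xi'\mathcal Dv=(\bar\eta-\eta_*)\xi'v+\partial_y(\xi'v)+(\eta_*-\omega'/\omega)\xi'v .$$
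The last summand is supported in $y\le2$. By (6.5), the three summands have the form and size of the three terms in (6.6).

2. We have $|a\omega\mathcal N|\lesssim|v|^2/(a\omega)+\mathsf e_t\lesssim t^{-1}e^{-2\delta Y}|v|+\mathsf e_t$. This contributes to $g_2$ and $g_0$.

3. The third term vanishes unless $\kappa>0$. In that case $a\lesssim k$, and $L_\infty$ annihilates $p_0$ and $p_0y+p_1$. So $L_\infty(p_0\zeta_t+p_1\partial_y\zeta_t)$ involves only derivatives of $\zeta_t$ of order at least two. Thus
$$|a(\partial_t-L)\Pi|\lesssim k|b|t^{-1}\mathbf 1_t+\mathsf e_t.$$
Its norm is $\lesssim|b|/(tH(\sqrt t))+t^{-3/2}\lesssim t^{-3/2}$, so it contributes to $g_0$.

4. The bracket in (6.2) equals
$$\zeta_t(\kappa_+p_0-\mathcal D\varphi)+(\kappa_+p_1-\varphi)\partial_y\zeta_t-\partial_y\Pi .$$
By (2.2), this is $O(\mathsf e_t+t^{-1/2}H(\sqrt t)\mathbf 1_t)$. By (6.5), the fourth term has norm $\lesssim kH(\sqrt t)^2/t=t^{-3/2}$, so it contributes to $g_0$.

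This proves (6.6).

### Step 3: closing the estimates

Apply Proposition 6 and Lemma 7 to Duhamel's formula
$$Z(t)=e^{(t-T)L}Z^0+\int_T^te^{(t-s)L}F(s)\,ds .$$
With $n(s,t)=s^{-3/2}+s^{-1}(s\wedge(t-s))^{-1/2}$, we obtain $|\langle\psi,F(s)\rangle|\lesssim s^{-3/2}$ and
$$\|v(t)\|_{(t)}\le C_0+C\int_T^tn(s,t)\,ds\le C_0+C/R,\tag{6.7}$$
$$\Big|\frac{a(t)}{K(t)}-m_0(t)-\int_T^t\langle\psi,F(s)\rangle\,ds\Big|\lesssim\int_T^t\frac st\,n(s,t)\,ds\lesssim t^{-1/2}.\tag{6.8}$$
In particular, $|a/K-m_0|\lesssim1/R$. For large $R$, these bounds strictly improve (6.3).

The bounds (6.3) hold at $t=T$. Suppose that the maximal interval on which they hold has a finite endpoint $t^*\ge T$. By (6.4) and (6.5), both $u$ and $X$ extend past $t^*$.

On a slightly longer interval, (F2) gives $|u|\le C'e^{-(\eta_0+2/R)x_+}$ for some finite $C'$. We may assume $\eta_*\le\eta_0+1/R$. Then the three norms in (6.6) are bounded on that interval by some finite constant. By Proposition 6, the contribution of $[t^*,t]$ to the Duhamel estimates tends to zero as $t\downarrow t^*$. So (6.3) persists beyond $t^*$, a contradiction.

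Hence the solution is global and (6.3) holds for all $t\ge T$. Since $\eta_*\ge\eta$, estimate (6.4) gives (1.2).

### Step 4: the position

By (6.8) and Lemma 7,
$$\frac{a(t)}{K(t)}=m_\infty+O_R(t^{-1/2}),\qquad m_\infty=\langle\psi,Z^0\rangle+\int_T^\infty\langle\psi,F\rangle\,ds .$$
By (6.3), $m_\infty\in[(2C_0)^{-1},2C_0]$. Take logarithms and undo the time shift, using $|K'|\lesssim K/t$. For $t\ge1$ this gives
$$X(t)=c_*t+\bar\eta^{-1}\log K(t)+x_1+O_R(t^{-1/2}),$$
with a constant $x_1=O_R(1)$. Two replacements remain.

First we replace $\bar\eta$ by $\eta$. They differ only if $b<0$, and then $|\bar\eta-\eta|\lesssim|b|$. By (1.4),
$$0\le\log K(t)-\log(2|b|)\lesssim\frac1{|b|\sqrt t}.$$
So this replacement costs a bounded constant and an error $O(t^{-1/2})$.

Next we replace $b$ by $\kappa\sqrt D$. If $\kappa=0$, both vanish. Otherwise their ratio is $1+O(\kappa)$. By (4.1), the difference $\log\mathcal F(b\sqrt t)-\log\mathcal F(\kappa\sqrt{Dt})$ is then a constant of size $O(\kappa)$, plus an error
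$$O\Big(\frac{|\kappa|}{1+|\kappa|\sqrt t}\Big)=O(t^{-1/2}).$$
This proves (1.3), with $|x_\infty|\le C_R$.

Finally, fix $u^0$ and a large $t$. The solution at time $t$ depends continuously on $\mu$ in $L^\infty$. Since $\|q_0(\cdot+h)-q_0\|_{L^\infty}\gtrsim1\wedge|h|$, estimate (1.2) gives
$$\limsup_{\mu\to0}|X_\mu(t)-X_0(t)|=O_R(1/t).$$
By (1.3), $\limsup_{\mu\to0}|x_\infty(u^0,\mu)-x_\infty(u^0,0)|=O_R(t^{-1/2})$. Letting $t\to\infty$ completes the proof. ∎
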